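\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sh}{sh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
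\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Hausdorff Dimension of Singular Vectors\\ on Nondegenerate Curves in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge2$. We prove that the totally irrational singular vectors on
any nondegenerate curve in $\R^n$ form a set of Hausdorff dimension at
least $1/(n+1)$. The bound is sharp: equality holds on almost every
translate of the curve. For the Veronese curve, it applies to the
transcendental numbers for which Dirichlet's theorem on polynomials of
degree $n$ can be improved by every constant factor. The proof builds a
tree of returns to compact sets lying deeper and deeper in the cusp.
Ratner's theorem supplies a continuation at each return, except near
certain algebraic lines, and these are avoided by discarding a small
part of the tree.
\end{abstract}

\section{Introduction}

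Fix an integer $n\ge2$ and put $d=n+1$. A point $x\in\R^n$ is
\emph{singular}, in the sense of Khintchine \cite{Kh}, when for each
$\eps>0$ the system
\[
 |p_0+p_1x_1+\dots+p_nx_n|\le\eps Q^{-n},\qquad
 0<\max_{1\le j\le n}|p_j|\le Q
\]
is solvable in integers once $Q$ is large. Let $\Sing(n)$ be the set of
singular points. It contains every rational affine hyperplane. Points
on no such hyperplane are called \emph{totally irrational}, and
$\Sing^*(n)$ denotes the totally irrational part of $\Sing(n)$. Put
\[
 a_t=\diag(e^{nt},e^{-t},\dots,e^{-t}),\qquad
 u(x)=\begin{pmatrix}1&x\\0&I_n\end{pmatrix},
\]
and let $\lambda(\Lambda)$ be the Euclidean length of a shortest
nonzero vector of $\Lambda$. By Dani \cite{Dani},
\begin{equation}\label{eq:dani}
 x\in\Sing(n)\iff\lambda\bigl(a_tu(x)\Z^d\bigr)\longrightarrow0 .
\end{equation}

The size of the singular set was found by Cheung \cite{Cheung} for
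$n=2$ and by Cheung and Chevallier \cite{CC} in general:
\begin{equation}\label{eq:CC}
 \dim_H\Sing(n)=\frac{n^2}{n+1}=n-1+\frac1{n+1}.
\end{equation}
Das, Fishman, Simmons, and Urba\'nski \cite{DFSU} obtained the
corresponding formula for matrices. Since the codimension in
\eqref{eq:CC} is less than one, a curve should meet $\Sing^*(n)$ in a
set of dimension $1/(n+1)$.

Much less is known on a prescribed submanifold. Kleinbock and Weiss
\cite{KW} showed that singular points have measure zero on
nondegenerate manifolds, and Shah and Yang \cite{SYaff} bounded their
dimension from above on affine subspaces. Kleinbock, Moshchevitin, and
Weiss \cite[Section~1.3]{KMW} discussed the question whether a
nondegenerate manifold must contain a totally irrational singular
point. They proved that it does when it is analytic of dimension at
least two. Their construction passes from one hyperplane section to
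another through a common point, which is not possible on a curve. For
plane curves, examples were found by Roy on the parabola and on
rational conics \cite{Roy1,Roy2}, and recently by Moshchevitin on
graphs of rational polynomials \cite{Mo}. We know of no published
result giving existence on an arbitrary nondegenerate curve, or on the
Veronese curve when $n\ge3$.

Let $I$ be an open interval. Call a $C^{n+1}$ map $x:I\to\R^n$ a
\emph{nondegenerate curve} if $x'(s),\dots,x^{(n)}(s)$ are linearly
independent for all $s\in I$. Every analytic curve not contained in a
hyperplane has a nondegenerate subarc.

\begin{theorem}\label{thm:main}
For every $n\ge2$ and every nondegenerate curve $x:I\to\R^n$,
\[
 \dim_H\{s\in I:x(s)\in\Sing^*(n)\}\ge\frac1{n+1}.
\]
\end{theorem}

No larger constant is possible.

\begin{corollary}\label{cor:sharp}
For every nondegenerate curve, the dimension
\[
 \dim_H\{s\in I:x(s)+b\in\Sing^*(n)\}
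\]
is at least $1/(n+1)$ for all $b\in\R^n$, and equals $1/(n+1)$ for
almost all $b$.
\end{corollary}

The Veronese curve $x(s)=(s,\dots,s^n)$ gives the following statement.

\begin{corollary}\label{cor:veronese}
Let $n\ge2$. Consider the transcendental $\xi\in\R$ such that, for each
$\eps>0$ and all large $Q$, some nonzero $P\in\Z[X]$ of degree at most
$n$ and height at most $Q$ satisfies $|P(\xi)|\le\eps Q^{-n}$. These
numbers have Hausdorff dimension at least $1/(n+1)$ in every open
interval.
\end{corollary}

The basic step of the proof follows the zero of a short integer linear
form for a time $\tau$. All trajectories from the resulting interval
then stay in the cusp for a further time at least $\tau/n-O(1)$. This
ratio gives the exponent $1/(n+1)$. The difficulty is to begin the next
step before the trajectory leaves the cusp, with only one parameter
available.

We overcome it in three stages. First, a form whose hyperplane is
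nearly tangent to the curve can be continued, provided that the forms
with the same zero are few and are also nearly tangent. Second,
Ratner's theorem gives a supply of nearly tangent forms at the next
return. One of them can be continued unless the tangent line is
extremely close to an algebraic line. Third, an encounter with such a
line can be traced back to a sparse set of earlier returns, which we
discard.

Following rational hyperplanes is Khintchine's idea, and the branching
count is that of \cite{Cheung,CC}. Trees of return times with
level-dependent parameters are used by Liao, Shi, Solan, and Tamam
\cite{LSST} and by B.~Yang \cite{Yang}. Unipotent invariance for limits
of expanding curves is due to Shah \cite{Shah09}. The covering argument
in Proposition~\ref{prop:limit} is a simple case of the linearization
method of Dani and Margulis \cite{DM}.

\emph{Organization of the paper.}
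Section~2 collects the quoted results and defines return times.
Section~3 constructs and studies clusters of nearly tangent forms.
Section~4 shows that clusters occur with positive frequency at return
times. Section~5 builds the tree, and Section~6 proves
Theorem~\ref{thm:main} and its corollaries.

\section{Lattices along the curve and return times}

Write $z=(z_0,z_1,z_E)\in\R\times\R\times\R^{n-1}$ and $z'=(z_1,z_E)$.
Put
\[
 F=\R e_0+\R e_1,\qquad E=F^\perp,\qquad \pi z=(z_0,z_1),\qquad
 [z,v]=z_0v_1-z_1v_0 .
\]
Let $U$ be the group of maps $u_\sigma z=z+\sigma z_1e_0$. The letter
$\Lambda$ denotes a unimodular lattice in $\R^d$. For a discrete
subgroup $\Pi$, we write $\Pi_\R$ for its span, $\norm\Pi$ for its
covolume in $\Pi_\R$, and $\Pi^*\subset\Pi_\R$ for its dual. Thus
$(g\Lambda)^*=g^*\Lambda^*$, where $g^*$ is the inverse transpose. A
primitive subgroup $\Pi\subset\Lambda^*$ has the same covolume as
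$\Lambda\cap\Pi^\perp$. Contraction of a multivector with $e_0$ is
denoted by $\iota$, and $\iota\Pi$ is the contraction of the wedge of a
basis of $\Pi$.

A line or plane $L\subset\R^d$ through the origin is \emph{algebraic
for} $\Lambda$ if it is defined over $\overline\Q$ in a basis of
$\Lambda^*$. Its \emph{degree} is the number $q$ of its conjugates
$L_1=L,L_2,\dots,L_q$ in $\C^d$. Choose Pl\"ucker vectors $\omega_j$ of
the $L_j$ whose symmetric product is integral and primitive. The
\emph{height} of $L$ is $\prod_j\norm{\omega_j}$. We use three standard
facts.
\begin{enumerate}
\item[(H1)] Only finitely many planes have degree and height below a
given bound.
\item[(H2)] Distinct planes of bounded degree and height at most $X$
are at distance $\gg X^{-O(1)}$, uniformly for $\Lambda$ in a compact
set. This is Liouville's inequality.
\item[(H3)] If $\Lambda^*$ is moved by a unipotent one-parameter group
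preserving $L$, then the height of $L$ tends to infinity unless the
group fixes every $\omega_j$. Indeed, each $\omega_j$ moves
polynomially.
\end{enumerate}

After shrinking $I$, permuting coordinates, and reparametrizing, assume
$x_1(s)=s$. Define
\[
 \Phi(s)p=\Bigl(p_0+\sum_{j=1}^np_jx_j(s),\ \sum_{j=1}^np_jx_j'(s),\
 p_2,\dots,p_n\Bigr),\qquad \Lambda(t,s)=a_t\Phi(s)\Z^d .
\]
The matrix $\Phi(s)u(x(s))^{-1}$ is bounded and commutes with $a_t$, so
\eqref{eq:dani} may be tested on $\Lambda(t,s)$. By Taylor's formula,
with $\sigma=e^{dt}h$, the transition from $\Lambda(t,s)$ to
$\Lambda(t,s+h)$ is
\begin{equation}\label{eq:trans}
 z\longmapsto\bigl(z_0+\sigma(z_1+O(h)\cdot z_E),\
 z_1+O(h)\cdot z_E,\ z_E\bigr).
\end{equation}
The dual transition preserves $y_0$ and has the form
\begin{equation}\label{eq:dual}
 y\longmapsto y-\sigma y_0e_1+O\bigl(|h|(\norm{y'}+|\sigma y_0|)\bigr).
\end{equation}
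For a primitive subgroup $\Gamma\subset\Z^d$, put
$\Gamma(t,s)=(a_t\Phi(s))^*\Gamma\subset\Lambda(t,s)^*$.

\subsection{Nondivergence and equidistribution}

\begin{theorem}[{\cite[Proposition~3.4 and Theorem~5.2]{KM}}]\label{thm:KM}
After shrinking $I$, there are $C,\beta>0$ such that the following
hold for all intervals $J\subset I$, all $t\ge0$, and all $\delta>0$.
\begin{enumerate}
\item[(i)] For each nonzero primitive $\Gamma$, the set of $s\in J$
with $\norm{\Gamma(t,s)}<\delta\sup_J\norm{\Gamma(t,\cdot)}$ has
measure at most $C\delta^\beta|J|$.
\item[(ii)] If $0<\rho\le1/d$ and
$\sup_J\norm{\Gamma(t,\cdot)}\ge\rho$ for all such $\Gamma$, then the
set of $s\in J$ with $\lambda(\Lambda(t,s))<\delta\rho$ has measure at
most $C\delta^\beta|J|$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{Ratner}, \cite[Proposition~3.2]{Shah91}}]\label{thm:ratner}
Consider the smallest algebraic subgroup of $\SL_d$ that contains $U$
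and is defined over $\Q$ in a basis of $\Lambda$. Its radical is
unipotent. If $G_\Lambda$ is the identity component of its group of
real points, then $\{u_\sigma\Lambda:\sigma\ge\sigma_0\}$ is dense in
$G_\Lambda\Lambda$ for every $\sigma_0$.
\end{theorem}

By its definition, $G_\Lambda$ fixes every rational tensor fixed by
$U$. The next result is needed only to start the construction.

\begin{theorem}[{\cite[Theorem~1.4]{SY}}]\label{thm:SY}
If $s$ is uniformly distributed in a fixed subinterval of $I$, then
$\Lambda(t,s)$ equidistributes in the space of unimodular lattices as
$t\to\infty$.
\end{theorem}

\subsection{Return times}

Given $\eps>0$, use Minkowski's theorem to choose
$\rho=\rho_\eps\le1/d$ such that $\lambda(\Lambda)<\eps$ whenever
$\Lambda^*$ has a nonzero primitive subgroup of covolume at most
$\rho$. For $J(t,s)=[s-e^{-dt},s+e^{-dt}]\subset I$, the \emph{return
time} $T=T_\eps(t,s)$ is the least $T\ge t$ such that
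\[
 \sup_{J(t,s)}\norm{\Gamma(T,\cdot)}\ge\rho
 \quad\text{for all nonzero primitive }\Gamma .
\]
Also put $D_\eps(t,s)=e^{T-t}\lambda(\Lambda(t,s)^*)$.

\begin{lemma}\label{lem:return}
The return time is finite, and $D_\eps(t,s)\gg\rho$. If $T>t$, then
some proper nonzero $\Gamma$ satisfies
$\sup_{J(t,s)}\norm{\Gamma(T,\cdot)}\le\rho$, and
\begin{equation}\label{eq:survive}
 \lambda(\Lambda(t',s'))<\eps\qquad(t\le t'\le T,\ s'\in J(t,s)).
\end{equation}
\end{lemma}

\begin{proof}
Since $\Phi(s')^*(1,x(s'))=e_0$, we have
$\norm{\Gamma(t',s')}\gg e^{t'}\norm{(1,x(s'))\wedge\Gamma}$. The
vectors $(1,x(s'))$ with $s'\in J=J(t,s)$ span $\R^d$. Hence
$\sup_J\norm{\Gamma(t',\cdot)}\ge c(J)e^{t'}\norm\Gamma$ for proper
nonzero $\Gamma$. So $T$ is finite, and only finitely many $\Gamma$
ever violate its defining condition. The assertions for $T>t$ follow by
continuity. Finally, a shortest vector $y\in\Lambda(t,s)^*$ has length
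$\ll e^{T-t}\norm y$ at time $T$, throughout $J$.
\end{proof}

\section{Clusters of accessible vectors}

This section concerns a single lattice $\Lambda$; the curve is replaced
by the orbit of $U$. A vector $v\in\Lambda$ with $v_1\ne0$ has a
\emph{root} $\alpha(v)=-v_0/v_1$, a \emph{direction} $v'/\norm{v'}$,
and a \emph{slope} $|v_1|/\norm{v'}$. Note that
$a_tu_{\alpha(v)}v=e^{-t}(0,v')$. We call $v$
\emph{$\eps$-accessible} if
\[
 \lambda(a_tu_{\alpha(v)}\Lambda)<\eps\qquad\text{for all }t\ge0 .
\]
This property is stable under small perturbations of $\Lambda$, since
$v$ itself guarantees the inequality for large $t$.

Let $0<\eta\le1/100$. An \emph{$(\eps,\eta)$-cluster} is a finite set
of $\eps$-accessible vectors with slopes in $(\eta,2\eta)$, divided
into $N(\eta)$ blocks, such that:
\begin{itemize}
\item the roots of different blocks lie in disjoint closed intervals;
\item every unit vector $\zeta=(\zeta_1,\zeta_E)$ with
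$\eta\le|\zeta_1|\le2\eta$ is at distance less than $\eta/20$ from the
direction of some member of each block.
\end{itemize}
Having a cluster is an open condition. The number $N(\eta)$ is fixed by
the next lemma.

\begin{lemma}\label{lem:position}
If $N(\eta)$ is large enough, the following holds. Let
$f:\R\to\R^{n-1}$ and $\tilde f:\R\to\R^n$ be nonzero polynomial maps
of degree at most two. Then every cluster has three members $v$, with
distinct roots $\alpha$, such that
\begin{equation}\label{eq:position}
 |f(\alpha)\cdot v_E|>\tfrac12\norm{f(\alpha)}\norm{v'},\qquad
 \tilde f(\alpha)\cdot v'\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Each map has at most two zeros. By Crofton's formula, its direction
traces a spherical curve of length at most $2\pi$. So, on the intervals
of all but $O(1/\eta)$ blocks, both directions are defined and stay
within $\eta/20$ of fixed unit vectors $e,\tilde e$. The cap of radius
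$\eta/4$ about $(3\eta/2,(1-9\eta^2/4)^{1/2}e)$ contains a point
$\zeta$ with $|\tilde e\cdot\zeta|\ge\eta/5$. A member of the block
with direction within $\eta/20$ of $\zeta$ satisfies
\eqref{eq:position}.
\end{proof}

\subsection{Existence of clusters}

\begin{proposition}\label{prop:clusters}
Suppose that $\Lambda$ has a proper nonzero rational subspace invariant
under $U$, and that
\begin{equation}\label{eq:nonres}
 \R e_1\text{ is not algebraic for }\Lambda,\qquad\text{or}\qquad
 \rank(\Lambda\cap e_1^\perp)<d/2 .
\end{equation}
\begin{enumerate}
\item[(i)] Either $\Lambda\cap E\ne0$, or $G_\Lambda$ does not preserve
$E$.
\item[(ii)] If some $b\in\Lambda$ has $b_1\ne0$ and $\norm b<\eps$,
then $\Lambda$ has an $(\eps,\eta)$-cluster for every $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of $G_\Lambda$. It contains
$X_0:z\mapsto z_1e_0$.

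(i) The invariant subspace lies in $e_1^\perp$ or contains $e_0$. Hence
$U$, and therefore $G_\Lambda$, fixes a nonzero vector of $\Lambda$ or
of $\Lambda^*$. Every $X\in\mathfrak g$ thus has determinant zero.

Suppose that $\Lambda\cap E=0$ and that $G_\Lambda$ preserves $E$. The
map $\bar X$ induced by $X$ on $\R^d/E$ has trace zero, because the
radical is unipotent. A rational $X$ kills a nonzero vector of
$\Lambda$, so $\bar X$ is nilpotent. By density, all $\bar X$ are
nilpotent. A linear space of nilpotent $2\times2$ matrices has
dimension at most one. Therefore
\[
 \pi Xz=(c(X)z_1,0)\qquad(X\in\mathfrak g),
\]
where $c$ is linear and $c(X_0)=1$.

A rational $X$ with $c(X)\ne0$ has both its kernel and its image in
$e_1^\perp$. Thus $\rank(\Lambda\cap e_1^\perp)\ge d/2$. Next, the
matrices of rank at most one in $\mathfrak g_\C$ form a variety over
$\Q$ containing $X_0$. Its algebraic points are Zariski dense, so one
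of them has $c(X)\ne0$. The kernel of this matrix is $\{z_1=0\}$, so
$\R e_1$ is algebraic. This contradicts \eqref{eq:nonres}.

(ii) Applying an element of $U$, assume $b_0=0$. Suppose first that
$0\ne w\in\Lambda\cap E$. Then $a_tu_\sigma w=e^{-t}w$ for all
$\sigma$. For $\sigma$ near zero, $a_tu_\sigma b$ stays shorter than
$\eps$ until $e^{-t}w$ is. So every vector with root near zero is
accessible. The lines through points of $\Lambda$ are dense in
projective space, and clusters exist.

Now suppose that $G_\Lambda$ does not preserve $E$. For $z\in E$ we
have $((X_0X-XX_0)z)_0=(Xz)_1$. Hence there is $X\in\mathfrak g$ for
which $z\mapsto(Xz)_0$ is nonzero on $E$. The linear form
\[
 \psi(z)=\frac{d}{dr}\Big|_{r=0}[e^{rX}b,e^{rX}z]
\]
equals $-b_1(Xz)_0$ on $E$. Thus the unit vectors $\zeta\in e_0^\perp$
with $\zeta_1\psi(\zeta)\ne0$ are dense in the sphere of $e_0^\perp$.
For such a $\zeta$, the function $[e^{rX}b,e^{rX}\zeta]$ changes sign
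at $r=0$. If $v\in\Lambda$ and $v/\norm v$ is close to $\zeta$, it
follows that $[e^{rX}b,e^{rX}v]=0$ for some small $r$.

In $e^{rX}\Lambda$, the vector $e^{rX}v$ has the same root as the short
vector $e^{rX}b$, and is therefore accessible. By
Theorem~\ref{thm:ratner} and stability, there are arbitrarily large
$\sigma$ for which $u_\sigma\Lambda$ has an accessible vector with
direction near $\zeta'$ and root near zero. Then $\Lambda$ has one with
root near $\sigma$. The blocks can now be chosen one after another.
\end{proof}

\subsection{Regular vectors and rigid clusters}

For $\alpha\in\R$ put $W_\alpha=\{z\in\Lambda:z_0+\alpha z_1=0\}$. A
vector $v$ with root $\alpha$ and slope in $(\eta,2\eta)$ is
\emph{$\eta$-regular} if
\[
 \rank W_\alpha<d/2,\qquad
 |z_1|\le4\eta\norm{z'}\quad\text{for all }z\in(W_\alpha)_\R .
\]

Given a cluster $\cV$, consider the planes whose Pl\"ucker vector
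$\omega$ satisfies
\begin{equation}\label{eq:incidence}
 \omega\cdot(z\wedge v)=0\qquad(v\in\cV,\ z\in W_{\alpha(v)}).
\end{equation}
The plane $F$ is a solution. Nearby planes are spanned by $e_0+\phi_0$
and $e_1+\phi_1$ with $\phi_0,\phi_1\in E$. With
$f(\alpha)=\phi_0+\alpha\phi_1$, the linearization of
\eqref{eq:incidence} is
\begin{equation}\label{eq:linear}
 v_1\,f(\alpha)\cdot z_E=z_1\,f(\alpha)\cdot v_E
 \qquad(v\in\cV,\ \alpha=\alpha(v),\ z\in W_\alpha).
\end{equation}
We call $\cV$ \emph{rigid} if this system forces $f=0$.

\begin{lemma}\label{lem:regular}
If $\Lambda\cap E=0$, then every $(\eps,\eta)$-cluster that is not
rigid has an $\eta$-regular member.
\end{lemma}

\begin{proof}
Let $f\ne0$ solve \eqref{eq:linear}. If $v$ satisfies the first
inequality in \eqref{eq:position}, then \eqref{eq:linear} gives
$|z_1|\le4\eta\norm{z'}$ on $(W_\alpha)_\R$. It remains to arrange the
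rank condition. Call a root $\alpha$ of the cluster \emph{large} if
$\rank W_\alpha\ge d/2$. If there are at most two large roots,
Lemma~\ref{lem:position} finishes the proof.

Suppose that $\alpha_1,\alpha_2,\alpha_3$ are large. The groups
$W_\alpha$ meet pairwise in $\Lambda\cap E=0$, so every large root has
rank exactly $d/2$. By \eqref{eq:linear}, for each root of the cluster
there is $c_\alpha$ with $f(\alpha)\cdot z_E=c_\alpha z_1$ on
$W_\alpha$. Let $q(\alpha)=q_0+q_1\alpha+q_2\alpha^2$ interpolate
$c_\alpha$ at $\alpha_1,\alpha_2,\alpha_3$. We claim that
$c_\alpha=q(\alpha)$ at every large root. Define
\[
 \psi(z)=(\phi_0\cdot z_E-q_0z_1,\ \phi_1\cdot z_E-q_1z_1+q_2z_0).
\]
On $W_\alpha$, its components satisfy
\begin{equation}\label{eq:psi}
 \psi_0+\alpha\psi_1=(c_\alpha-q(\alpha))z_1 .
\end{equation}
In particular, $\psi$ and $\pi$ map $W_{\alpha_j}$ into the same line
of $\R^2$, for $j=1,2,3$.

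Identify $\Q\Lambda$ with $M\oplus M$ so that the spaces
$\Q W_{\alpha_j}$ are the two summands and the diagonal. Choose
coordinates on $\R^2$ in which the three lines are the axes and the
diagonal. Then $\pi=\mu\oplus\mu$ and $\psi=\mu'\oplus\mu'$ for
$\Q$-linear maps $\mu,\mu':M\to\R$, and $\mu$ is injective. For a
fourth large root $\alpha$, the space $\Q W_\alpha$ is the graph of a
rational endomorphism $B$ of $M$. Since $\pi W_\alpha$ lies in a line,
and by \eqref{eq:psi},
\[
 \mu B=\kappa\mu,\qquad \mu'(B-\kappa)=c\mu
\]
for real numbers $\kappa,c$, where $c=0$ exactly when
$c_\alpha=q(\alpha)$. Injectivity of $\mu$ shows that the minimal
polynomial of $\kappa$ over $\Q$ annihilates $B$. So $B$ is
diagonalizable over $\C$, and $\mu'(B-\kappa)^2=0$ forces $c=0$. This
proves the claim.

Apply Lemma~\ref{lem:position} with $\tilde f=(-q,f)$. A member
satisfying \eqref{eq:position} has $c_\alpha\ne q(\alpha)$, so its root
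is not large.
\end{proof}

\begin{lemma}\label{lem:rigid}
Suppose that $\Lambda\cap E=0$ and that $\cV$ is rigid. Then $F$ is
algebraic for $\Lambda$, its conjugates span $\C^d$, and every other
conjugate meets $F_\C$ only in $0$. Moreover, for $g$ near the
identity,
\begin{equation}\label{eq:rigid}
 \max_{v,z}|[gz,gv]|\asymp\dist(g^*F,F),
\end{equation}
where $v\in\cV$ and $z$ runs through a fixed basis of $W_{\alpha(v)}$.
\end{lemma}

\begin{proof}
The equations \eqref{eq:incidence} are rational, and their differential
at $F$ is injective. So $F$ is an isolated complex solution, and is
algebraic. Its conjugates are solutions too. If one of them met $F_\C$
in a line, the two Pl\"ucker vectors would span a pencil of planes
solving \eqref{eq:incidence}, contrary to isolation. The sum of the
conjugates is rational, and a vector of $\Lambda$ orthogonal to it lies
in $E$. Hence the sum is $\C^d$. Finally, $[gz,gv]$ is the left side of
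\eqref{eq:incidence} at the plane $(g^*)^{-1}F$, so injectivity of the
differential gives \eqref{eq:rigid}.
\end{proof}

\section{Distribution at the return time}

We now give conditions on $\Lambda(t,s)$ under which a definite
proportion of $J(t,s)$ carries clusters at the return time. Fix $\eps$,
and put $\rho=\rho_\eps$ and $\kappa=\eps\rho/2$.

Let $\cS$ be the space of discrete subgroups $\Pi\subset\R^d$ with
$\lambda(\Pi)=1$, with the Chabauty topology. It is compact and
metrizable. The \emph{shape} of a lattice is
\[
 \sh(\Lambda)=\Lambda^*/\lambda(\Lambda^*)\in\cS .
\]
Put $p_\sigma y=(0,y_1-\sigma y_0,y_E)$. Call $\Pi\in\cS$
\emph{transverse} if $\Pi_\R\cap F=0$. Call it \emph{admissible} if:
\begin{itemize}
\item its rank $m$ exceeds $d/2$, and $\Pi_\R\cap F=\R e_0$;
\item $e_0$ is not in the span of any subgroup of smaller rank;
\item for $\sigma=1$ or $\sigma=-1$,
\begin{equation}\label{eq:skew}
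 \lambda\bigl((p_\sigma\Pi)^*\bigr)\le\kappa\norm{p_\sigma\Pi}^{-1/m}.
\end{equation}
\end{itemize}

\subsection{Limit measures}

\begin{proposition}\label{prop:limit}
Let $t_i\to\infty$, $J_i=J(t_i,s_i)$, $T_i=T_\eps(t_i,s_i)$, and
$D_i=D_\eps(t_i,s_i)$. Assume one of the following:
\begin{enumerate}
\item[(a)] $D_i\to\infty$;
\item[(b)] $\sh\Lambda(t_i,s_i)$ converges to a transverse group
$\Pi_\infty$;
\item[(c)] $\sh\Lambda(t_i,s_i)$ converges to an admissible group
$\Pi_\infty$.
\end{enumerate}
Then $T_i-t_i\to\infty$, and the laws of $\Lambda(T_i,s)$, for $s$
uniform in $J_i$, are tight. Let $\Lambda$ have any limit law. With
positive probability, $\Lambda$ has $(\eps,\eta)$-clusters for all
$\eta$. In cases \textup{(a)} and \textup{(b)}, the event that
$\Lambda\cap E=0$ and $F$ is algebraic for $\Lambda$ has probability
zero.
\end{proposition}

\begin{proof}
\emph{Step 1: tightness.}
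We have $\lambda(\Lambda(t_i,s_i)^*)\ll1$. In cases (b) and (c) this
minimum tends to zero, since $\rank\Pi_\infty<d$. As $D_i\gg\rho$, we
get $T_i-t_i\to\infty$ in every case. Tightness follows from
Theorem~\ref{thm:KM}(ii). By Lemma~\ref{lem:return} and
\eqref{eq:dual}, almost surely $\Lambda^*$ has a proper nonzero
subgroup $\Pi$ with $\norm{u_\sigma^*\Pi}\le\rho$ for all $\sigma$. A
bounded polynomial is constant, so $\Pi^\perp$ is a rational
$U$-invariant subspace.

Call a sequence of primitive subgroups $\Gamma_i\subset\Z^d$ of
constant rank \emph{bounded} if it is zero or
$\sup_{J_i}\norm{\Gamma_i(T_i,\cdot)}=O(1)$. Then $\Gamma_i(T_i,s)$ is
tight as well, and its limit is a primitive subgroup
$\Pi\subset\Lambda^*$. We introduce finitely many random objects below,
and pass to subsequences so that all of them converge jointly in law.

\emph{Step 2: shears.}
For a bounded sequence put $\chi_i=\norm{\iota\Gamma_i(T_i,s_i)}$. By
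\eqref{eq:dual}, replacing $s_i$ by any $s\in J_i$ changes this number
by a factor $1+o(1)$. Call the sequence \emph{active} if
$\chi_ie^{d(T_i-t_i)}\to\infty$. Otherwise we may assume that these
numbers are bounded.

For an active sequence, the form $y\mapsto y_0/\chi_i$ on
$\Gamma_i(T_i,s)$ has norm $(1+o(1))/\norm{\Gamma_i(T_i,s)}$. Its limit
is $y\mapsto\ell\cdot y$ for some nonzero $\ell\in\Pi_\R$. Translate
$s$ by $\sigma e^{-dT_i}/\chi_i=o(|J_i|)$. By \eqref{eq:dual}, the
effect in the limit is
\begin{equation}\label{eq:shear}
 y\longmapsto y-\sigma(\ell\cdot y)e_1 .
\end{equation}
The law of the covolume of the image of $\Pi$ is therefore independent
of $\sigma$. This covolume tends to infinity with $\sigma$ unless
$e_1\in\Pi_\R\cap\ell^\perp$. So $e_1\in\Pi_\R\cap\ell^\perp$ almost
surely. The maps \eqref{eq:shear} then form a unipotent group on
$\Pi_\R$, and they preserve the law of $(\Pi,\ell)$.

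\emph{Step 3: for an active sequence, $\Pi\cap\ell^\perp$ is the limit
of a bounded sequence.}
Let $m$ be the largest rank that $\Pi\cap\ell^\perp$ has with positive
probability. We may assume $m>0$. Choose $R,p>0$ such that, with
probability greater than $p$, it has rank $m$ and covolume less than
$R$. Let $\mathcal F_i$ consist of the primitive
$\Delta\subset\Gamma_i$ of rank $m$ with
$\norm{\iota\Delta(T_i,s_i)}\le\delta_i\chi_i$. If $\delta_i\to0$
slowly enough, then for large $i$ the set
\[
 A_i=\{s\in J_i:\norm{\Delta(T_i,s)}<R\text{ for some }
 \Delta\in\mathcal F_i\}
\]
has measure at least $p|J_i|$. Limits of members of $\mathcal F_i$ with
bounded covolume are orthogonal to $\ell$. Fix $R'>R$. By maximality of
$m$, the set of $s$ at which two distinct members have covolume at most
$R'$ has measure $o(|J_i|)$.

Suppose that every $\Delta\in\mathcal F_i$ has
$\sup_{J_i}\norm{\Delta(T_i,\cdot)}>R'$. The components of the sets
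$\{s\in J_i:\norm{\Delta(T_i,s)}<R'\}$ cover $A_i$. Each compact subset
of $A_i$ has a subcover of multiplicity at most two.
Theorem~\ref{thm:KM}(i), applied on these components, gives
\[
 p|J_i|\le2C(R/R')^\beta|J_i|+o(|J_i|).
\]
This is false for large $R'$ and large $i$. So there is a bounded
sequence $\Delta_i\in\mathcal F_i$. Its limit is a primitive subgroup
of rank $m$ in $\Pi\cap\ell^\perp$, and hence equals that group almost
surely.

\emph{Step 4: the end of the chain.}
The constant sequence $\Z^d$ is active, with $\ell=e_0$. In particular,
the law of $\Lambda$ is $U$-invariant. Repeating Step~3 gives
\[
 \Lambda^*=\Pi^0\supsetneq\Pi^1\supsetneq\dots\supsetneq\Pi^r,\qquad
 \Pi^{j+1}=\Pi^j\cap\ell_j^\perp,\qquad r\ge1,
\]
where $\Pi^j$ comes from an active sequence for $j<r$, and $\Pi^r$
comes from an inactive sequence $\Gamma_i$.

Suppose $\Pi^r\ne0$. At a suitable $s\in J_i$, the group
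$\Gamma_i(T_i,s)$ has a basis of bounded vectors, and these satisfy
$|y_0|\ll\chi_i\ll e^{-d(T_i-t_i)}$. The corresponding basis of
$\Gamma_i(t_i,s_i)$ has lengths $\ll e^{-(T_i-t_i)}$. In the shape,
these lengths become $\ll1/D_i$. So we are not in case (a), and we may
assume $D_i\to D\in(0,\infty)$. The rescaled groups converge to a
primitive subgroup $\Pi'\subset\Pi_\infty$. By \eqref{eq:dual},
\[
 \Pi^r=D\,p_\sigma\Pi',\qquad\sigma\text{ uniform in }[-1,1].
\]
The span of this group can contain $e_1$ only if $\Pi'_\R\cap F\ne0$.
Thus one of the following holds:
\begin{enumerate}
\item[(I)] $e_1\notin\Pi^r_\R$ almost surely;
\item[(II)] we are in case (c), and $\Pi^r=D\,p_\sigma\Pi_\infty$.
\end{enumerate}

\emph{Step 5: conclusion.}
We first check \eqref{eq:nonres}. In case (I), apply Poincar\'e
recurrence and (H3) to the shears of $\Pi^{r-1}$. Almost surely, if
$\R e_1$ is algebraic, then all its conjugates are fixed, and hence
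orthogonal to $\ell_{r-1}$. Their sum is rational, so it lies in the
span of $\Pi^r$. This contradicts (I), so $\R e_1$ is almost surely not
algebraic. In case (II), $e_1=-p_\sigma e_0/\sigma$ lies in no proper
rational subspace of $\Pi^r_\R$. Hence
$\Lambda\cap e_1^\perp=\Lambda\cap(\Pi^r)^\perp$, which has rank less
than $d/2$.

Next, call a vector $z$ \emph{useful} if $\norm z<\eps$ and $z_1\ne0$.
For $j<r$, Kronecker's theorem gives
\[
 Z_j:=\overline{(\Pi^j)^*+\R\ell_j}
 =\{z\in\Pi^j_\R:z\cdot\Pi^{j+1}\subset\Z\}\supset(\Pi^{j+1})^* .
\]
With positive probability, $Z_{r-1}$ contains a useful vector. In case
(I), take a short vector in $\Pi^{r-1}_\R$ orthogonal to $\Pi^r$ but
not to $e_1$. In case (II), $\norm{Dp_\sigma\Pi_\infty}$ is
proportional to $|\sigma|$. By the definition of $T_i$, it is at least
$\rho$ at $\sigma=\pm1$. So \eqref{eq:skew} gives a nonzero vector of
length less than $\eps$ in $(\Pi^r)^*$, for $\sigma$ near one endpoint.
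It is useful because $e_1$ lies in no proper rational subspace of
$\Pi^r_\R$.

The shears act on $(\Pi^j)^*$ by $z\mapsto z+\sigma z_1\ell_j$. So, if
$Z_j$ contains a useful vector, some shear of $(\Pi^j)^*$ with rational
$\sigma$ contains one. By invariance, if the first event has positive
probability, then $(\Pi^j)^*$ itself contains a useful vector with
positive probability. Downward induction gives this for
$(\Pi^0)^*=\Lambda$. Proposition~\ref{prop:clusters}(ii) now supplies
the clusters.

Finally, apply recurrence and (H3) to $U$. Almost surely, if $F$ is
algebraic, then $U$ fixes the rational tensor $\omega_1\cdots\omega_q$.
The connected group $G_\Lambda$ then preserves the line of each factor,
so it preserves $E$. Proposition~\ref{prop:clusters}(i) gives
$\Lambda\cap E\ne0$.
\end{proof}

\subsection{A uniform return statement}

Let $\cA_\eta\subset\cS$ be the set of groups contained in the cone
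$\norm y\le2\norm{y_E}/\eta$. It is compact, and its members are
transverse. We shall use the following observation twice. If nonzero
vectors $z,v$ satisfy
\begin{equation}\label{eq:cone}
 |z_0|\ge\norm{z'},\qquad v_0=0,\qquad |v_1|\ge\eta\norm v,
\end{equation}
then every $y$ orthogonal to both lies in this cone. Indeed,
$|y_0|\le\norm{y'}\le\norm{y_E}/\eta$.

\begin{proposition}\label{prop:uniform}
There is $\eta=\eta(\eps)$ with the following property. Let $\cW$ be an
open set containing every lattice that has $(\eps,\eta')$-clusters for
all $\eta'$. Then there are a compact $\cK\subset\cW$, an open set
$\cO$ with $\cA_\eta\subset\cO\subset\cS$, and $c,M>0$ such that:
\begin{enumerate}
\item[(i)] if $t\ge M$, and either $\sh\Lambda(t,s)\in\cO$ or
$D_\eps(t,s)\ge M$, then $\Lambda(T_\eps(t,s),s')\in\cK$ for a
proportion at least $c$ of $s'\in J(t,s)$;
\item[(ii)] if $v$ is an $\eta$-regular vector of any lattice
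$\Lambda$, then $\sh(a_\tau u_{\alpha(v)}\Lambda)\in\cO$ for
arbitrarily large $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every compact set of transverse or admissible groups has a
neighbourhood for which (i) holds with suitable $\cK,c,M$. Otherwise,
shrink the neighbourhood, let $\cK$ exhaust $\cW$, and let $c\to0$ and
$M\to\infty$. The counterexamples give a limit law with no mass on
$\cW$, contrary to Proposition~\ref{prop:limit}. Let $\cO_1$ be such a
neighbourhood of $\cA_\eta$. The value of $\eta$, depending only on
$\kappa$, is specified below.

Let $v$ be regular. We may assume $\alpha(v)=0$, and that
$\sh(a_\tau\Lambda)\notin\cO_1$ for all large $\tau$. Put
$\Pi_\tau=a_\tau^*(\Lambda^*\cap W_0^\perp)$. Its span is independent
of $\tau$, has dimension $m>d/2$, and is the smallest rational subspace
containing $e_0$. The distance from $e_1$ to this span lies in
$[\eta,4\eta]$. Since $W_0$ is contracted by $e^{-\tau}$, dual vectors
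outside $\Pi_\tau$ have length $\gg e^\tau$. Hence the distance between
$\sh(a_\tau\Lambda)$ and $\Pi_\tau/\lambda(\Pi_\tau)$ tends to zero.

We claim that there is $M_1$, depending only on $\cO_1$, such that the
last successive minimum satisfies
$\lambda_m(\Pi_\tau)\le M_1\lambda(\Pi_\tau)$ for all large $\tau$. If
this inequality fails, transference gives a nonzero $z\in\Pi_\tau^*$
with $\norm z\lambda(\Pi_\tau)\ll1/M_1$. Minimality of the span gives
$z_0\ne0$. Increase $\tau$, if necessary, until $|z_0|\ge\norm{z'}$.
The bound persists, because $\norm{z'}$ decreases like $e^{-\tau}$ and
$\lambda(\Pi_\tau)$ grows at most like $e^\tau$. By integrality, all
vectors of $\Pi_\tau$ shorter than a small multiple of
$M_1\lambda(\Pi_\tau)$ are orthogonal to $z$. They are also orthogonal
to $v$. For large $M_1$ and $\tau$, \eqref{eq:cone} puts the shape in
$\cO_1$. This proves the claim.

Let $\cB_0$ consist of the $\Pi\in\cS$ of rank $m>d/2$ such that
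\[
 e_0\in\Pi_\R,\qquad \eta\le\dist(e_1,\Pi_\R)\le4\eta,\qquad
 \lambda_m(a_t^*\Pi)\le M_1\lambda(a_t^*\Pi)\quad(t\ge0).
\]
This set is compact. A subgroup of rank $j$ whose span contains $e_0$
has its covolume multiplied by $e^{(j-d)t}$ under $a_t^*$. The last
condition therefore excludes such subgroups with $j<m$. So the set
$\cB\subset\cB_0$ on which \eqref{eq:skew} holds for $\sigma=1$ or $-1$
is a compact set of admissible groups.

We show that each $\Pi\in\cB_0$ satisfies \eqref{eq:skew} for some
$\sigma$ with $0<|\sigma|\le1/\eta$. Rescale to $\norm\Pi=1$. Choose an
orthonormal basis of $\Pi_\R$ consisting of $e_0$, a vector
$\cos\vartheta\,e_1+\sin\vartheta\,e$ with $e\in E$, and vectors of
$E$. Here $\eta\le\sin\vartheta\le4\eta$, and
$\norm{p_\sigma\Pi}=|\sigma|\sin\vartheta$. A vector
$b=(b_0,b_1,b'')\in\Pi^*$, written in this basis, corresponds to the
vector of $(p_\sigma\Pi)^*$ with orthonormal coordinates
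\[
 \Bigl(-\frac{b_0}\sigma,\
 \frac{b_1+b_0\cos\vartheta/\sigma}{\sin\vartheta},\ b''\Bigr).
\]
At $\sigma_b=-b_0\cos\vartheta/b_1$, its length is at most $2\norm b$.

Suppose that some nonzero $b$ has $\norm b\le\kappa/3$. Then $b_0\ne0$.
If $|\sigma_b|\le1/\sin\vartheta$, take $\sigma=\sigma_b$. Otherwise
$|b_1|\le|b_0|\sin\vartheta$, and $\sigma=1/\sin\vartheta$ gives length
at most $3\norm b$. Either choice gives \eqref{eq:skew}. If there is no
such $b$, the covering radius of $\Pi^*$ is bounded in terms of
$\kappa$. Then some $b$ has $\norm b\le C(\kappa)$ and
$\sigma_b\in[1,2]$. This gives \eqref{eq:skew} provided that
$2C(\kappa)\le\kappa(8\eta)^{-1/d}$, which is our choice of
$\eta\le1/100$.

Finally, $p_{\pm1}a_t^*=e^tp_{\pm e^{-dt}}$. Hence a time shift
$t\ge(\log\eta)/d$ turns the value of $\sigma$ just found into $\pm1$.
So $\Pi_\tau/\lambda(\Pi_\tau)\in\cB$ for arbitrarily large $\tau$. The
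set $\cB$ does not depend on $\Lambda$ or $v$. Take for $\cO$ the union
of $\cO_1$ and a neighbourhood of $\cB$ for which (i) holds.
\end{proof}

\section{The tree and the global schedule}

For $k\ge1$ put $\eps_k=1/k$ and $\eta_k=\eta(\eps_k)$. Let $\cW_k$ be
the open set of lattices having both an $(\eps_k,\eta_k)$-cluster and
an $(\eps_k,\eta_{k+1})$-cluster. Proposition~\ref{prop:uniform} gives
$\cK_k,\cO_k,c_k,M_k$. For $k\ge2$, every lattice in
$\cK_{k-1}\cup\cK_k$ has an $(\eps_{k-1},\eta_k)$-cluster. By
compactness, it has one whose lengths and roots are less than $R_k$ in
absolute value. We take $R_k\ge1$ increasing. In this section, implied
constants may depend on $k$.

\subsection{Steps and children}

Let $k\ge2$ and $\Lambda(t,s)\in\cK_{k-1}\cup\cK_k$. A \emph{step of
level $k$} from $(t,s)$ consists of a member $v$ of such a cluster and
a time $\tau\in[\tau_k,2\sqrt t]$. Put
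\[
 \hat t=t+\tau,\qquad \hat s=s+\alpha(v)e^{-dt},\qquad
 J=J(\hat t,\hat s),\qquad T=T_{\eps_k}(\hat t,\hat s).
\]
We require that $(\hat t,\hat s)$ satisfy the hypothesis of
Proposition~\ref{prop:uniform}(i) at level $k$. By \eqref{eq:trans},
\begin{equation}\label{eq:model}
 \Lambda(t+\tau',\hat s)=\bigl(1+O(e^{d(\tau'-t)})\bigr)
 a_{\tau'}u_{\alpha(v)}\Lambda(t,s)\qquad(0\le\tau'\le\tau).
\end{equation}
For large $t$, the image of $v$ at time $T$ thus has length
$\ll e^{n(T-\hat t)-\tau}$ throughout $J$. This also bounds the
covolume of the orthogonal subgroup of the dual lattice. The definition
of $T$ gives
\begin{equation}\label{eq:window}
 n(T-\hat t)\ge\tau-O(1),\qquad\text{that is,}\qquad
 d(T-\hat t)\ge T-t-O(1).
\end{equation}

Below we select a subset of $J$ of measure at least $c_k|J|/2$ on which
$\Lambda(T,\cdot)\in\cK_k$. Remove its points within $4R_{k+1}e^{-dT}$
of the ends of $J$, and take a maximal $8R_{k+1}e^{-dT}$-separated
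subset of the rest. For $s'$ in this subset, $(T,s')$ is a \emph{child}
of $(t,s)$. Its \emph{interval} has centre $s'$ and radius
$2R_{k+1}e^{-dT}$. This interval lies in $J$, and contains the interval
$J$ of any step of level $k$ or $k+1$ from the child. By
\eqref{eq:window}, we can fix $\tau_k\ge1$ so large that $T>\hat t$ and
the number $N$ of children satisfies
\begin{equation}\label{eq:children}
 N\gg e^{d(T-\hat t)},\qquad N\ge e^{(1-1/k)(T-t)} .
\end{equation}

Call $\Lambda$ \emph{$(H,\delta)$-special} if some plane $L$, algebraic
for $\Lambda$, has degree and height at most $H$, has conjugates
spanning $\C^d$, and satisfies $\dist(L,F)\le\delta$.

\begin{lemma}\label{lem:step}
There is $H_k$ such that, if $t\ge H_k$ and
$\Lambda(t,s)\in\cK_{k-1}\cup\cK_k$, then one of the following holds:
\begin{enumerate}
\item[(i)] there is a step of level $k$ from $(t,s)$;
\item[(ii)] $\Lambda(t,s)$ is $(H_k,e^{-\sqrt t})$-special, for a plane
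with $\norm{e_1\wedge\iota\omega_j}\ge\norm{\iota\omega_j}/H_k$ for all
$j\ne1$.
\end{enumerate}
The steps can be chosen so that, along any sequence of them with
$\tau\to\infty$, the shapes $\sh\Lambda(\hat t,\hat s)$ approach
$\cA_{\eta_k}$.
\end{lemma}

\begin{proof}
By compactness, it suffices to treat $\Lambda(t,s)=g\Lambda_0$, where
$\Lambda_0$ is fixed with cluster $\cV$, the matrix $g$ is near the
identity, and $t$ is large. Then $g\cV$ is a cluster in $g\Lambda_0$.

Suppose $0\ne w\in\Lambda_0\cap E$. Use any member of $g\cV$, and fix
$\tau\ge\tau_k$ with $e^{-\tau}\norm w<\rho_{\eps_k}/2$. As $g\to1$ and
$t\to\infty$, the image of $w$ stays shorter than $\rho_{\eps_k}$
throughout $J$ for longer and longer after $\hat t$. So
$T-\hat t\to\infty$, while $\Lambda(\hat t,\hat s)$ converges. Hence
$D_{\eps_k}(\hat t,\hat s)\ge M_k$ eventually, and (i) holds.

If $\cV$ has a regular member, Proposition~\ref{prop:uniform}(ii) and
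\eqref{eq:model} give (i) with a fixed $\tau$.

In the remaining case $\cV$ is rigid, by Lemma~\ref{lem:regular}. Put
$L=g^*F$ and $\delta=\dist(L,F)$. If $\delta\le e^{-\sqrt t}$, then
Lemma~\ref{lem:rigid} gives (ii). Here we use that $\iota\omega_j$ lies
in $L_j$, whose distance from $e_1$ is bounded below for $j\ne1$.
Otherwise, choose $z,v$ attaining the maximum in \eqref{eq:rigid}. Put
$\alpha=\alpha(gv)$, and define $\tau$ by
\[
 e^{d\tau}|(u_\alpha gz)_0|=\norm{(gz)'} .
\]
Then $d\tau=\log(1/\delta)+O(1)$, so $\tau\in[\tau_k,2\sqrt t]$. The
vectors $a_\tau u_\alpha gz$ and $a_\tau u_\alpha gv$ satisfy
\eqref{eq:cone} and have length $\ll e^{-\tau}$. Every dual vector
shorter than a small multiple of $e^\tau$ is orthogonal to both. So, by
\eqref{eq:model}, the shape approaches $\cA_{\eta_k}$ as $\tau$ and $t$
grow. This gives (i). Only this case has unbounded $\tau$, which proves
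the last assertion.
\end{proof}

We always use the steps chosen in this proof. Let $H_k'\ge H_k$ be
increasing constants, large in terms of $H_k$ and $R_{k+1}$, as
required in Lemma~\ref{lem:backward} below.

\begin{lemma}\label{lem:long}
There is $B_k$ such that, for a step of level $k$ with $t\ge B_k$ and
$T-t\ge B_k$, the proportion of $s'\in J$ for which $\Lambda(T,s')$
lies in $\cK_k$ and is $(H_{k+1}',1/B_k)$-special is less than $c_k/2$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $B_k\to\infty$. Along a
subsequence, either $\tau$ is bounded and
Proposition~\ref{prop:limit}(a) applies, or $\tau\to\infty$ and
Proposition~\ref{prop:limit}(b) applies. By (H1), the
$(H_{k+1}',\delta)$-special lattices in $\cK_k$ form a closed set. The
limit law gives it mass at least $c_k/2$ for every $\delta>0$, and
hence for $\delta=0$. But for $\delta=0$ the plane $F$ is algebraic and
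$\Lambda\cap E=0$. This contradicts Proposition~\ref{prop:limit}.
\end{proof}

A step with $T-t\ge B_k$ is called \emph{long}. Children are selected
among all $s'\in J$ with $\Lambda(T,s')\in\cK_k$, except that a long
step omits the special lattices of Lemma~\ref{lem:long}.

\subsection{Construction of the tree}

A node $(t,s)$ is \emph{$k$-special} if $\Lambda(t,s)$ is
$(H_k',e^{-t^{1/3}})$-special. It is \emph{$k$-bad} if the plane can
also be chosen with
\begin{equation}\label{eq:bad}
 \norm{e_1\wedge\iota\omega_j}\ge\gamma_k\norm{\omega_j}
 \quad\text{for some }j .
\end{equation}
The constant $\gamma_k>0$ is fixed in Lemma~\ref{lem:backward}. The
starting times $t^{(2)}<t^{(3)}<\cdots$ of the levels are chosen last.
They are so large that all statements made for large $t$ at level $k$
hold for $t\ge t^{(k)}$. In particular, a child in a long step of level
$k$ is neither $(k+1)$-special nor $k$-special.

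By Theorem~\ref{thm:SY}, there are pairs $(\hat t,\hat s)$ with
$\hat t\to\infty$ whose shapes converge to $\Z e_n\in\cA_{\eta_2}$.
Take one with $\hat t\ge t^{(2)}$, far along this sequence. By
Propositions~\ref{prop:limit} and~\ref{prop:uniform}, we can select
$\gg e^{d(T-\hat t)}$ children from $J(\hat t,\hat s)$ as above, with
lattices in $\cK_2$ and none of them $2$-special. They form the first
generation and have level $2$. The number $w=T-\hat t$ can be made as
large as we wish.

The tree continues by two rules.
\begin{itemize}
\item A $k$-bad node of level $k$ has no children. Every other node of
level $k$ makes a step of level $k$.
\item A child $(T,s')$ of a node of level $k$ has level $k+1$ if
$T\ge t^{(k+1)}$ and it is not $(k+1)$-special. Otherwise it has level
$k$.
\end{itemize}
The next lemma shows that the required steps exist.

\begin{lemma}\label{lem:backward}
For suitable $H_k'$ and $\gamma_k$, a node of level $k$ that is not
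$k$-bad never satisfies Lemma~\ref{lem:step}\textup{(ii)}.
\end{lemma}

\begin{proof}
Suppose that $(t,s)$ does, with a plane of degree $q$. Its conjugates
span, so $2q\ge d$. Define $\xi\in[0,\infty]$ by
\[
 e^{-d\xi}=\max_{j\ne1}\norm{\iota\omega_j}/\norm{\omega_j}.
\]
Write $\omega=e_0\wedge\iota\omega+\omega^\circ$. Then
\begin{equation}\label{eq:back}
 a_{-r}^*\omega=e^{-2r}\bigl(e^{dr}e_0\wedge\iota\omega
 +\omega^\circ\bigr).
\end{equation}
For $0\le r\le\xi$, the norm of $\omega_j$ with $j\ne1$ is multiplied
by at most $2e^{-2r}$. That of $\omega_1$ is multiplied by at most
$e^{(d-2)r}$. So the height is multiplied by at most
$2^qe^{(d-2q)r}\le2^q$. The distance to $F$ remains
$\ll e^{-\sqrt t}$.

Consider an ancestor of level $k$ at time $t-r$ with $r\le\xi$, the
node itself being allowed. Its lattice is obtained from
$a_{-r}\Lambda(t,s)$ by a transition \eqref{eq:trans} with
$|\sigma|\le2R_{k+1}$. Since $u_\sigma^*F=F$, the transported plane is
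at distance $\ll e^{-\sqrt t}+e^{-d(t-r)}$ from $F$. Its height is
bounded in terms of $H_k$ and $R_{k+1}$. We take $H_k'$ above this
bound. Then the ancestor is $k$-special.

Take the earliest such ancestor. Being $k$-special, it is neither the
first node of level $k$ on its branch nor a child in a long step. So
its parent has level $k$ and precedes it by less than $B_k$. Therefore
$r>\xi-B_k$. For the index $j$ defining $\xi$, \eqref{eq:back} shows
that the transported vector satisfies
$\norm{\iota\omega_j}\gg e^{-dB_k}\norm{\omega_j}$. By \eqref{eq:dual},
the direction of $\iota\omega_j$ has changed by only
$O(e^{-d(t-r)})$. So \eqref{eq:bad} holds if $\gamma_k$ is a small
multiple of $e^{-dB_k}/H_k$. This ancestor is then $k$-bad. That is
impossible, since $(t,s)$ is not bad and bad nodes have no children.
\end{proof}

\subsection{The mass of the bad nodes}

Give the first generation total mass one, equally divided. Divide the
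mass of each node equally among its children.

\begin{lemma}\label{lem:separation}
There is $\theta_k>0$ with the following property. Let $t$ be large,
and let $(t,s),(\tilde t,\tilde s)$ be $k$-special nodes of level at
most $k$ with
\[
 |t-\tilde t|\le\theta_kt^{1/3},\qquad
 e^{dt}|s-\tilde s|\le e^{2d\theta_kt^{1/3}} .
\]
Then their planes are images of the same plane under $(a_t\Phi(s))^*$
and $(a_{\tilde t}\Phi(\tilde s))^*$.
\end{lemma}

\begin{proof}
Put $X=e^{\theta_kt^{1/3}}$. By \eqref{eq:dual}, the dual transition
and its inverse have norm $X^{O(1)}$, and they move $F$ by at most
$X^{O(1)}e^{-dt}$. Transport the second plane to the first lattice.
Both planes then have height $X^{O(1)}$, and their distance is
$\ll X^{O(1)}e^{-t^{1/3}}$. For small $\theta_k$, (H2) forces them to
coincide.
\end{proof}

\begin{proposition}\label{prop:mass}
The starting times and $w$ can be chosen so that the nodes without
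children have total mass at most $1/2$.
\end{proposition}

\begin{proof}
Fix $k$ and a large integer $m$, and put $m'=m-\theta_km^{1/3}$.
Consider the $k$-bad nodes of level $k$ with time in $[m,m+1)$. We
claim that an interval of length $e^{-dm'}$ contains $O(1)$ of them.

By Lemma~\ref{lem:separation}, the nodes in such an interval share one
plane. Suppose that $(t,s)$ and $(\tilde t,\tilde s)$ satisfy
\eqref{eq:bad} for the same conjugate, with Pl\"ucker vectors $\omega$
and $\tilde\omega$. Put $\sigma=e^{dt}(\tilde s-s)$. The main term of
the transition sends $\omega$ to $\omega-\sigma e_1\wedge\iota\omega$.
So $\norm{\tilde\omega}\gg|\sigma|\norm\omega$ if $|\sigma|$ is large.
On the other hand,
$\gamma_k\norm{\tilde\omega}\le\norm{\iota\tilde\omega}\ll\norm\omega$.
Hence $\sigma=O(1)$. The nodes have disjoint intervals of length
$\gg e^{-dm}$, and the number of conjugates is bounded. This proves the
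claim.

Now consider a step with $t\le m'<T$. Its interval $J$ contains
$\ll1+e^{d(m'-\hat t)}$ of these nodes. By \eqref{eq:children}, their
total mass, relative to the mass of the node making the step, is
\begin{equation}\label{eq:loss}
 \ll\bigl(e^{-d(T-\hat t)}+e^{-d(T-m')}\bigr)e^{-(m-T)/2}.
\end{equation}
By \eqref{eq:window}, $d(T-\hat t)\ge T-m'-O(1)$. So \eqref{eq:loss} is
$\ll e^{-\theta_km^{1/3}/2}$. The nodes making such steps have total
mass at most one.

It remains to treat the case in which the time $T$ of the first
generation exceeds $m'$. We choose $t^{(k)}$, for $k\ge3$, after the
first generation, so this case occurs only for $k=2$. The bound
\eqref{eq:loss} still applies. Its first term now contributes
$\ll e^{-dw}e^{-(m-T)/2}$, whose sum over $m\ge T-1$ is $\ll e^{-dw}$.

The series $\sum_me^{-\theta_km^{1/3}/2}$ converges. So we can make the
mass lost at level $k$ at most $2^{-k}$, for each $k\ge2$.
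\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each infinite branch determines a point $s\in I$. By
Proposition~\ref{prop:mass}, the masses define a measure $\mu$ on these
points, of total mass at least $1/2$. By \eqref{eq:children}, it has no
atoms.

We first show that the level tends to infinity on almost every branch.
Suppose that it stabilizes at $k$. Then all late nodes are
$(k+1)$-special, so all late steps have length less than $B_k$. By
Lemma~\ref{lem:separation}, their planes are images of a single plane
$L\subset\R^d$ defined over $\overline\Q$. Thus $(a_t\Phi(s))^*L\to F$
along the times of the nodes. By \eqref{eq:back} with $r=-t$, this
forces $e_0\in\Phi(s)^*L$, that is, $(1,x(s))\in L$. There are
countably many such $L$, and a nondegenerate curve meets each
hyperplane in a discrete set. So only countably many $s$ arise in this
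way. For the same reason, $x(s)$ is totally irrational for all but
countably many $s$. We discard both sets.

Let $(t_j,s_j)$ be a remaining branch, with limit $s$. Consider its
step from $t_j$, of level $k$. Accessibility, \eqref{eq:model}, and
\eqref{eq:trans} give $\lambda(\Lambda(t,s))\le3\eps_{k-1}$ for
$t_j\le t\le\hat t_j$. For $\hat t_j\le t\le t_{j+1}$,
\eqref{eq:survive} gives $\lambda(\Lambda(t,s))<\eps_k$. Since
$k\to\infty$, we obtain $x(s)\in\Sing^*(n)$.

By \eqref{eq:children}, the mass $m_j$ of the $j$-th node satisfies
$m_j\le e^{-(1-o(1))t_j}$. Let $t_j\le t<t_{j+1}$. The ball
$B(s,e^{-dt})$ meets no other interval of the same generation. It meets
the intervals of $O(e^{d(t_{j+1}-t)})$ children. Hence
\[
 \mu\bigl(B(s,e^{-dt})\bigr)\le
 m_j\min\bigl\{1,C_ke^{-d(t-\hat t_j)}\bigr\},
\]
where $C_k$ comes from \eqref{eq:children}. We may assume
$t^{(k)}\ge C_k$. Also $\hat t_j\le t_j+2\sqrt{t_j}$. So the right side
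is at most $e^{-(1-o(1))t}$, and
\[
 \liminf_{r\to0}\frac{\log\mu(B(s,r))}{\log r}\ge\frac1d
\]
for $\mu$-almost every $s$. The mass distribution principle gives
dimension at least $1/d=1/(n+1)$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:sharp} and~\ref{cor:veronese}]
Every translate of a nondegenerate curve is nondegenerate, which gives
the lower bound in Corollary~\ref{cor:sharp}. The map
$(s,b)\mapsto(s,x(s)+b)$ is a diffeomorphism of $I\times\R^n$. By
\eqref{eq:CC}, the set of $(s,b)$ with $x(s)+b\in\Sing(n)$ has
dimension $n+1/(n+1)$. By \cite[Theorem~7.7]{Mattila}, almost every
fibre of its projection to $b$ has dimension at most $1/(n+1)$.

For Corollary~\ref{cor:veronese}, apply Theorem~\ref{thm:main} to the
Veronese curve and remove the countably many algebraic numbers. The
constant term of each resulting polynomial is $O_\xi(Q)$, so including
it in the height changes $Q$ only by a bounded factor.
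\end{proof}

\begin{remark}
We do not prove an upper bound for an individual curve. In particular,
the argument does not decide whether equality holds in
Corollary~\ref{cor:veronese}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Cheung} Y.~Cheung, Hausdorff dimension of the set of singular
pairs, \emph{Ann. of Math.} 173 (2011), 127--167.

\bibitem{CC} Y.~Cheung and N.~Chevallier, Hausdorff dimension of
singular vectors, \emph{Duke Math. J.} 165 (2016), 2273--2329.

\bibitem{Dani} S.~G. Dani, Divergent trajectories of flows on
homogeneous spaces and Diophantine approximation, \emph{J. Reine Angew.
Math.} 359 (1985), 55--89.

\bibitem{DM} S.~G. Dani and G.~A. Margulis, Limit distributions of
orbits of unipotent flows and values of quadratic forms, \emph{Adv.
Soviet Math.} 16 (1993), 91--137.

\bibitem{DFSU} T.~Das, L.~Fishman, D.~Simmons, and M.~Urba\'nski, A
variational principle in the parametric geometry of numbers,
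\emph{Adv. Math.} 437 (2024), 109435.

\bibitem{Kh} A.~Khintchine, \"Uber eine Klasse linearer diophantischer
Approximationen, \emph{Rend. Circ. Mat. Palermo} 50 (1926), 170--195.

\bibitem{KM} D.~Kleinbock and G.~A. Margulis, Flows on homogeneous
spaces and Diophantine approximation on manifolds, \emph{Ann. of Math.}
148 (1998), 339--360.

\bibitem{KMW} D.~Kleinbock, N.~Moshchevitin, and B.~Weiss, Singular
vectors on manifolds and fractals, \emph{Israel J. Math.} 245 (2021),
589--613.

\bibitem{KW} D.~Kleinbock and B.~Weiss, Friendly measures, homogeneous
flows and singular vectors, \emph{Contemp. Math.} 385 (2005), 281--292.

\bibitem{LSST} L.~Liao, R.~Shi, O.~N. Solan, and N.~Tamam, Hausdorff
dimension of weighted singular vectors in $\R^2$, \emph{J. Eur. Math.
Soc.} 22 (2020), 833--875.

\bibitem{Mattila} P.~Mattila, \emph{Geometry of Sets and Measures in
Euclidean Spaces}, Cambridge University Press, 1995.

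\bibitem{Mo} N.~Moshchevitin, Approximation to a real number and its
cube by rational numbers, arXiv:2611.35899.

\bibitem{Ratner} M.~Ratner, Raghunathan's topological conjecture and
distributions of unipotent flows, \emph{Duke Math. J.} 63 (1991),
235--280.

\bibitem{Roy1} D.~Roy, Approximation to real numbers by cubic algebraic
integers~I, \emph{Proc. London Math. Soc.} 88 (2004), 42--62.

\bibitem{Roy2} D.~Roy, Rational approximation to real points on conics,
\emph{Ann. Inst. Fourier} 63 (2013), 2331--2348.

\bibitem{Shah91} N.~A. Shah, Uniformly distributed orbits of certain
flows on homogeneous spaces, \emph{Math. Ann.} 289 (1991), 315--334.

\bibitem{Shah09} N.~A. Shah, Equidistribution of expanding translates
of curves and Dirichlet's theorem on Diophantine approximation,
\emph{Invent. Math.} 177 (2009), 509--532.

\bibitem{SY} N.~A. Shah and P.~Yang, Limit distributions of expanding
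translates of shrinking submanifolds and non-improvability of
Dirichlet's approximation theorem, arXiv:1809.05570.

\bibitem{SYaff} N.~A. Shah and P.~Yang, An upper bound of the Hausdorff
dimension of singular vectors on affine subspaces, \emph{Trans. Amer.
Math. Soc. Ser. B} 11 (2024); arXiv:2311.05834.

\bibitem{Yang} B.~Yang, Slowly divergent trajectories for weighted
singular vectors in $\R^2$, arXiv:2607.24161.

\end{thebibliography}

\end{document}
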